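\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{introdef}[introtheo]{Definition}
\newtheorem{deftn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\def\A{\mathbb A}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\Gm{\mathbb G_m}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\Qp{\overline{\mathbb Q}_p}
\def\O{\mathcal O}
\def\I{\mathcal I}
\def\K{\mathcal K}
\def\X{\mathcal X}
\def\tX{\widetilde{\mathcal X}}
\def\br{\mathbf r}
\def\Gr{\mathrm{Gr}}
\def\GL{\mathrm{GL}}
\def\St{\mathrm{St}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
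\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\title{Cohomology of Kisin varieties\\ and of Barsotti--Tate deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kisin varieties of semisimple $\varphi$-modules, for any reductive group and any weight $\mu$ (with $p\geq5$ outside the linear case). Their cohomology, with coefficients in the intersection complex of the Schubert variety, is pure and lies in even degrees. Its dimension is the multiplicity of a character of a finite torus in the representation $V_\mu$ of the dual group. For $\GL_d$ and its restrictions of scalars we compute every Betti number. This gives the $\ell$-adic cohomology of the Barsotti--Tate deformation spaces of a semisimple mod $p$ Galois representation, in any dimension and over any $p$-adic field with $p$ odd: it is even, and its rank is the number of CM types of lifts. We also show that a multiplicity of the Steinberg representation counts certain irreducible components of Kisin varieties.
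\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\bigskip
\noindent\hrulefill
\bigskip

Kisin varieties first appeared in \cite{Kis} as closed fibres of projective modifications of flat deformation rings. Pappas and Rapoport \cite{PR09} then gave them a group-theoretic form, close to that of affine Deligne--Lusztig varieties. They matter because they control the shape of the deformation space, as Kisin showed for connected components. In rank two their geometry has been described by Hellmann \cite{Hel} and by Imai, who also studied their zeta functions \cite{Im1,Im2}. In higher rank, Caruso \cite{Car} estimated their dimension for the trivial representation, Savel \cite{Sav} considered restrictions of scalars, and Chen and Nie \cite{CN} studied connectedness for irreducible representations. In \cite[\S4]{Car}, Caruso asks for exact formulas, for finer invariants such as the zeta function and the Euler characteristic, and for a theory covering other groups and other Frobenius operators.

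This article deals with the whole cohomology, for all semisimple $\varphi$-modules. The answer is governed by the representations of the Langlands dual group, restricted to its finite group of $\F_p$-points.

\medskip

We begin with the definitions. Let $k=\overline\F_p$, $K=k((u))$ and $\O=k[[u]]$. Fix an integer $b\geq2$ and a prime $\ell\neq p$; the arithmetic case is $b=p$. Let $G$ be a connected reductive group over $k$, with maximal torus and Borel subgroup $T\subset B$, Weyl group $W$ and cocharacter lattice $Y$. Let $\rho_G$ be the half-sum of the positive roots. Let $\sigma_0$ be an automorphism of $(G,B,T)$ of finite order on $Y$, and let $\sigma$ be the endomorphism of $G(K)$ obtained by composing $\sigma_0$ with $u\mapsto u^b$.

Put $\Gr=G(K)/G(\O)$, $L_\lambda=u^\lambda G(\O)$ and $\Gr_\lambda=G(\O)L_\lambda$. We write $\inv(gL_0,g'L_0)=\mu$ when $\mu$ is dominant and $g^{-1}g'L_0\in\Gr_\mu$. For $A\in G(K)$ set $\Phi L=A\sigma(L)$. The \emph{Kisin varieties} are
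$$\X_\mu(A)=\{L\in\Gr\mid\inv(L,\Phi L)=\mu\},\qquad
\X_{\leq\mu}(A)=\bigcup_{\nu\leq\mu}\X_\nu(A),$$
with their reduced structure. The varieties of \cite{Car} with $h=0$ are those for $G=\GL_d$, $\sigma_0=1$ and $A=1$. By the \emph{linear case} we mean $G=\GL_d^f$, with $\sigma_0$ shifting the factors cyclically.

Let $\I_\mu$ be the intersection complex of $\overline{\Gr}_\mu$, normalised to be $\Ql$ in degree $0$ on $\Gr_\mu$. It defines a $G(K)$-equivariant complex on $\Gr\times\Gr$, which we pull back to $\X_{\leq\mu}(A)$ by $L\mapsto(L,\Phi L)$. All three complexes are written $\I_\mu$.

\begin{introdef}
Let $A=u^\tau n$ with $\tau\in Y$ and $n\in N_G(T)(k)$. Let $w$ be the automorphism of $Y$ induced by $\mathrm{Ad}(n)\circ\sigma_0$, and let $x\in Y\otimes\Q$ be the solution of $x=\tau+bwx$. The roots $\alpha$ with $\langle\alpha,x\rangle\in\Z$ form a $w$-stable root system $R_x$. We call $A$ \emph{standard} if $w$ preserves a system of positive roots of $R_x$. An element of $G(K)$ is \emph{semisimple} if it has the form $g^{-1}A\sigma(g)$ with $A$ standard.
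\end{introdef}

In the linear case with $b=p$, the $\varphi$-module of every semisimple Galois representation is semisimple in this sense (\S\ref{subsec:def}). For general $G$, so is every $u^\tau n$ for which $w$ has order prime to $p$ (Remark~\ref{rem:ss}). Kisin varieties depend only on the $\sigma$-conjugacy class, so we may take $A$ standard.

Let $\hat G\supset\hat T$ be the dual group and $V_\mu$ its irreducible representation of highest weight $\mu$. Let $\hat T_w\subset\hat T$ be the finite subgroup with character group $Y/(bw-1)Y$, and let $\chi_A$ be the restriction of $\tau$ to $\hat T_w$.

\begin{introtheo}\label{th:coh}
Let $A$ be standard and $\mu$ dominant. Assume that we are in the linear case or that $p\geq5$. Then $H^i(\X_{\leq\mu}(A),\I_\mu)=0$ for odd $i$. Over a large enough finite field $\F_q$, the only Frobenius eigenvalue on $H^{2i}$ is $q^i$. Moreover
$$\dim H^*(\X_{\leq\mu}(A),\I_\mu)=\dim\Hom_{\hat T_w}(\chi_A,V_\mu).$$
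\end{introtheo}

No genericity is required, and $\mu$ may be arbitrarily large compared with $p$. The choice of coefficients matters: with constant coefficients there can be odd cohomology, already for $\GL_3$ and $A=1$ (Corollary~\ref{cor:odd}).

In the linear case we obtain the individual Betti numbers. A point of $\Gr$ is then a family of lattices $L=(L_j)_{j\in\Z/f}$. Given integers $\br=(r_{j,s})$ in $[0,d]$, with $j\in\Z/f$ and $1\leq s\leq e$, let $\tX_\br(A)$ be the projective variety of chains
$$L=L^0\supset L^1\supset\dots\supset L^e=\Phi L,\qquad
uL^{s-1}\subset L^s,\qquad \dim_kL_j^{s-1}/L_j^s=r_{j,s}.$$

\begin{introtheo}\label{th:pav}
In the linear case, if $A$ is semisimple, then $\tX_\br(A)$ is paved by affine spaces. Its Poincar\'e polynomial is the explicit sum \eqref{eq:poincare}.
\end{introtheo}

Formula \eqref{eq:poincare} determines the Betti numbers in Theorem~\ref{th:coh}. It also determines the dimension of $\X_\mu(A)$ and its zeta function over a large finite field (Remark~\ref{rem:invert}).

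We now come to deformation spaces. Let $p>2$, let $F/\Q_p$ be a finite extension, and let $\bar\rho:G_F\to\GL_d(k)$ be continuous and semisimple. Write it as a sum of irreducible representations
$$\bar\rho=\bigoplus_c\Ind_{F_c}^F\bar\chi_c,$$
with $F_c/F$ unramified and $\bar\chi_c$ a character. Fix an integer $r_\kappa\in[0,d]$ for each embedding $\kappa:F\to\Qp$. Let $\Lambda$ be the ring of integers of a large enough coefficient field. Let $R_\br$ be the framed deformation ring over $\Lambda$ of the crystalline lifts whose Hodge--Tate weights at $\kappa$ are $1$ with multiplicity $r_\kappa$ and $0$ with multiplicity $d-r_\kappa$. (The cyclotomic character has weight $1$.) Put
$$\mathcal D_\br(\bar\rho)=\Spec(R_\br\otimes_\Lambda\Qp).$$

A \emph{CM type} of $\bar\rho$ of signature $\br$ is a family of subsets $\Sigma_c\subset\Hom_{\Q_p}(F_c,\Qp)$, with $r_\kappa$ elements in all above each $\kappa$, such that $\bar\chi_c=\prod_{\iota\in\Sigma_c}\omega_\iota$ on inertia. Here $\omega_\iota$ is the reduction of the Lubin--Tate character of $F_c$ composed with $\iota$. Thus CM types classify the lifts $\bigoplus\Ind\chi_c$ of the given weights, with $\chi_c$ a crystalline lift of $\bar\chi_c$, up to unramified twists of the $\chi_c$.

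\begin{introtheo}\label{th:def}
The groups $H^i_{\text{\rm\'et}}(\mathcal D_\br(\bar\rho),\Z_\ell)$ are free, and they vanish for odd $i$. The sum of their ranks is the number of CM types of $\bar\rho$ of signature $\br$. The individual ranks are given by \eqref{eq:poincare} with $b=p$.
\end{introtheo}

So the deformation space behaves like a smooth projective variety with a torus action whose fixed points are the CM types. If $k_F$ and $k_c$ are the residue fields, the total rank is also the multiplicity of the character $(\bar\chi_c)$ of $\prod k_c^\times\subset\GL_d(k_F)$ in $\bigotimes_\kappa\bigwedge^{r_\kappa}k^d$. It is therefore additive over the Jordan--H\"older factors of this representation, as in the Breuil--M\'ezard conjecture.

Our last result concerns irreducible components, in the situation $A=1$ of \cite{Car}. For an irreducible component $Z$ of $\X_\mu(1)$, let $\lambda_Z$ be the dominant coweight such that $\Gr_{\lambda_Z}$ contains the generic point of $Z$.

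\begin{introtheo}\label{th:St}
Assume that $\sigma_0=1$ and that $b$ is a prime power. Every irreducible component $Z$ of $\X_\mu(1)$ satisfies
$$\dim Z\leq\langle\rho_G,\mu-(b-1)\lambda_Z\rangle+\dim G/B.$$
The number of components for which equality holds is the multiplicity $[V_\mu:\St]$ of the Steinberg representation of $\hat G(\F_b)$ in the Weyl module of highest weight $\mu$.
\end{introtheo}

This is a counterpart of the Chen--Zhu formula for affine Deligne--Lusztig varieties, proved in \cite{Nie,ZZ}.

\paragraph{Outline of the method and plan of the article}

The operator $\Phi$ contracts the pro-unipotent radical of the parahoric subgroup attached to $x$. In \S\ref{sec:strat} we use this to replace the condition $\inv(L,\Phi L)=\mu$, stratum by stratum, by a Schubert condition with respect to a fixed lattice. The fixed point was exploited in rank two in \cite{PR09}. The closest earlier work is \cite[\S2]{CN}. When $R_x$ is empty, Chen and Nie use the Lang map of an Iwahori subgroup to show that the strata are connected. For minuscule weights, including a version with chains of lattices, they show that the strata are irreducible and find their dimension.

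In \S\ref{sec:coh} we recognise the straightened strata as attracting sets of a $\Gm$-action involving loop rotation. Such hyperbolic localisations \cite{Bra} of $\I_\mu$ were studied by Patimo \cite{Pat}. When $R_x$ is not empty, the Lang map can fail to be bijective. We get around this by letting $A$ vary in a unipotent family, and then recovering the central fibre through the Springer resolution. Section~\ref{sec:lin} treats the linear case and deformation spaces. It uses the splitting models of \cite{PR05}, which Bartlett \cite{Bar} has already applied to resolve deformation rings. Theorem~\ref{th:St} is proved in \S\ref{sec:comp}, and \S\ref{sec:persp} lists what remains open.

\numberwithin{equation}{section}

\section{Straightening the strata}\label{sec:strat}

Fix a standard element $A=u^\tau n$ and a $w$-stable positive system $R_x^+$. We also write $\Phi$ for the endomorphism $g\mapsto A\sigma(g)A^{-1}$ of $G(K)$ and for the map $\lambda\mapsto\tau+bw\lambda$ on $Y$. Then $\Phi(gL)=\Phi(g)\Phi L$ and $\Phi L_\lambda=L_{\Phi\lambda}$.

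\subsection{Attracting sets}\label{subsec:attr}

An affine root $a=(\alpha,m)$ is viewed as the function $a(v)=m-\langle\alpha,v\rangle$ on $Y\otimes\Q$. Its root group $U_a=U_\alpha(ku^m)$ fixes $L_\lambda$ if and only if $a(\lambda)\geq0$. We call $a(x)$ the \emph{depth} of $a$. The map $\Phi$ sends $U_a$ linearly onto $U_{a'}$, where
\begin{equation}\label{eq:depth}
a'=(w\alpha,\ bm+\langle w\alpha,\tau\rangle),\qquad a'(x)=b\cdot a(x).
\end{equation}

The parahoric subgroup attached to $x$ is $M\ltimes P^+$. Here $M$ is the connected reductive group generated by $T$ and the $U_a$ of depth $0$. The pro-unipotent group $P^+$ is generated by $T(1+u\O)$ and the $U_a$ of positive depth. The root system of $M$ is $R_x$. By \eqref{eq:depth}, $\Phi$ preserves $P^+$ and induces an automorphism $\theta$ of $M$. This automorphism preserves $T$ and the unipotent subgroup $U\subset M$ defined by $R_x^+$.

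Put $I=U\ltimes P^+$, and call $a$ \emph{positive} if $U_a\subset I$. We use the following standard consequences of the Bruhat decomposition.

\begin{itemize}
\item[(a)] $\Gr$ is the disjoint union of the cells $C_\lambda=IL_\lambda$, for $\lambda\in Y$. Consider the positive affine roots with $a(\lambda)<0$. Let $J_\lambda^0$ be the product of the corresponding $U_a$ of depth zero, and $J_\lambda^+$ the product of the others. The orbit maps
$$J_\lambda^0\to UL_\lambda,\qquad J_\lambda^+\to P^+L_\lambda,\qquad J_\lambda^0\times J_\lambda^+\to C_\lambda$$
are isomorphisms. Multiplication $J^0_\lambda\times U^\lambda\to U$ is also an isomorphism, where $U^\lambda$ is the stabiliser of $L_\lambda$ in $U$.

\item[(b)] The orbit $MP^+L_\lambda$ retracts $M$-equivariantly onto the flag variety $ML_\lambda$. The fibres are the $P^+$-orbits.

\item[(c)] Let $T\times\Gm$ act on $\Gr$, the second factor rescaling $u$. Each $v\in Y\otimes\Q$ gives a cocharacter $\gamma_v$ of this torus whose weight on $U_a$ is $a(v)$, up to a common positive factor. The cocharacter $\gamma_x$ centralises $M$. Choose $x'$ with $a(x')>0$ for all positive $a$. Then $C_\lambda$ is the set of points that $\gamma_{x'}$ attracts to $L_\lambda$.
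\end{itemize}

\begin{rem}\label{rem:ss}
The pair $(M,\theta)$ is defined for any $A=u^\tau n$. If $w$ has order prime to $p$, so has $\theta$. Then $\theta$ preserves a Borel subgroup of $M$ and a maximal torus $mTm^{-1}$ in it \cite[7.5]{St}. Hence $m^{-1}A\sigma(m)=m^{-1}\theta(m)A$ is standard.
\end{rem}

\subsection{The change of variables}

\begin{lemme}\label{lem:contr}
For every $\lambda\in Y$, the following morphism is an isomorphism:
$$M\times J_\lambda^+\to M\times P^+L_\lambda,\qquad
(m,g)\mapsto\big(m,\ m^{-1}\Phi(g)^{-1}m\,gL_\lambda\big).$$
\end{lemme}

\begin{proof}
Use the root coordinates $z=(z_a)$ on $J_\lambda^+\simeq P^+L_\lambda$. Let $g,g'\in J_\lambda^+$ have coordinates $z,z'$, and let $F_a(z,z')$ be the coordinates of $m^{-1}\Phi(g')^{-1}m\,gL_\lambda$. These are polynomials whose coefficients are regular functions of $m$, and $F_a(z,0)=z_a$.

By \eqref{eq:depth} we have $\gamma_x(t)\cdot\Phi(g')=\Phi(\gamma_x(t^b)\cdot g')$. Since $\gamma_x$ centralises $M$, the polynomial $F_a$ is homogeneous of degree $a(x)$ when $z_c$ has degree $c(x)$ and $z'_c$ has degree $b\,c(x)$. Each monomial of $F_a-z_a$ contains a primed variable. All degrees are positive and $b>1$, so such a monomial involves only roots $c$ with $c(x)<a(x)$. The map $z\mapsto F(z,z)$ is therefore unitriangular.
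\end{proof}

Write $L\in C_\lambda$ as $gL_\lambda$, with $g=g_0g_+\in J_\lambda^0J_\lambda^+$. For $v\in U$ define
$$\Psi(v,L)=\Phi(g)^{-1}v^{-1}L\in C_\lambda.$$
By construction,
\begin{equation}\label{eq:straight}
(L,\ v\Phi L)=v\Phi(g)\cdot\big(\Psi(v,L),\ L_{\Phi\lambda}\big).
\end{equation}

\begin{prop}\label{prop:straight}
\textup{(i)} There is an isomorphism $U\times C_\lambda\simeq\A^{\dim U}\times C_\lambda$ whose second component is $\Psi$.

\textup{(ii)} Suppose that $\psi:J_\lambda^0\to UL_\lambda$, $g_0\mapsto\theta(g_0)^{-1}g_0L_\lambda$, is an isomorphism. Then $\Psi(1,\cdot)$ is an automorphism of $C_\lambda$.
\end{prop}

\begin{proof}
Put $m=\theta(g_0)^{-1}v^{-1}g_0\in U$ and $L'=m^{-1}\Phi(g_+)^{-1}m\,g_+L_\lambda$. Then $\Psi(v,L)=mL'$. By Lemma~\ref{lem:contr}, $(g_0,m,L')\in J_\lambda^0\times U\times P^+L_\lambda$ is a system of coordinates on $U\times C_\lambda$.

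Write $m=g_0's$ with $g_0'\in J^0_\lambda$ and $s\in U^\lambda$. As $s$ preserves $P^+L_\lambda$, we may use the coordinates $(g_0,s,g_0',sL')$ instead. The last two are the coordinates of $\Psi(v,L)$ in $C_\lambda$, and the first two range over an affine space of dimension $\dim U$. This proves (i).

For $v=1$, the element $m$ is a function of $g_0$, and $(g_0,sL')$ is a system of coordinates on $C_\lambda$. The map $g_0\mapsto g_0'$ is $\psi$, which gives (ii).
\end{proof}

\section{Cohomology of the varieties $\X_{\leq\mu}(A)$}\label{sec:coh}

All the objects below are defined over a finite field. We call a graded Frobenius module \emph{even} if it vanishes in odd degrees and if, over a large enough $\F_q$, its only eigenvalue in degree $2i$ is $q^i$. Evenness passes to subquotients. For $H_c^*$, it passes from the strata of a finite stratification to their union, and it is unaffected by a product with an affine space.

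We use the theorem of Bia\l ynicki-Birula \cite{BB}. If $\Gm$ acts on a smooth projective variety with finitely many fixed points, then the attracting sets form a paving by affine spaces. The dimension of each cell is the number of positive tangent weights at its fixed point.

\subsection{A family of Kisin varieties}

\begin{lemme}\label{lem:hyp}
For all $\lambda,\nu\in Y$, the cohomology $H^*_c(C_\lambda\times\{L_\nu\},\I_\mu)$ is even.
\end{lemme}

\begin{proof}
On $\Gr\times\{L_\nu\}$, the complex $\I_\mu$ is the intersection complex of $u^\nu\overline\Gr_{\mu^*}$, where $\mu^*=-w_0\mu$. Let $\pi:Z\to u^\nu\overline\Gr_{\mu^*}$ be the translate of a Demazure resolution. It is equivariant under $T\times\Gm$, since $u^\nu$ normalises this torus. The variety $Z$ embeds in a product of affine flag varieties, and no affine root vanishes at $x'$. So $\gamma_{x'}$ has finitely many fixed points on $Z$.

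By (c), $\pi^{-1}(C_\lambda)$ is the union of the attracting cells whose fixed point lies over $L_\lambda$. Hence $H_c^*(\pi^{-1}(C_\lambda),\Ql)$ is even. By the decomposition theorem \cite{BBD}, the cohomology in the statement is a direct summand of it. It is a Frobenius-equivariant subquotient, because the perverse filtration and the decomposition by supports are canonical.
\end{proof}

Consider the family
$$\mathfrak X=\{(m,L)\in M\times\Gr\mid\inv(L,m\Phi L)\leq\mu\}\longrightarrow M,$$
whose fibre at $m$ is $\X_{\leq\mu}(mA)$. It is projective. Indeed, choose a Euclidean norm on $Y$ invariant under $W$ and $\sigma_0$. If $(m,L)\in\mathfrak X$ and $L\in\Gr_\lambda$, the triangle inequality in the building gives
$$b\|\lambda\|\leq\|\lambda\|+\|\mu\|+\|\inv(L_0,mAL_0)\|,$$
and the last term is bounded on $M$.

Let $\K$ be the direct image on $M$ of the pull-back of $\I_\mu$ by $(m,L)\mapsto(L,m\Phi L)$. Its stalk $\K_1$ is the cohomology we want. The action $g\cdot(m,L)=(gm\theta(g)^{-1},gL)$ makes $\K$ equivariant under $\theta$-conjugation.

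\begin{prop}\label{prop:average}
The cohomology $H_c^*(U,\K)$ is even.
\end{prop}

\begin{proof}
Stratify $U\times\Gr$ by the sets $U\times C_\lambda$. Only finitely many of them meet $\mathfrak X$. By \eqref{eq:straight} and the equivariance of $\I_\mu$, the complex on $U\times C_\lambda$ is the pull-back under $\Psi$ of $\I_\mu|_{C_\lambda\times\{L_{\Phi\lambda}\}}$. Now apply Proposition~\ref{prop:straight}(i) and Lemma~\ref{lem:hyp}.
\end{proof}

\subsection{Return to the central fibre}

\begin{prop}\label{prop:even}
Under the hypotheses of Theorem~\ref{th:coh}, the stalk $\K_1$ is even.
\end{prop}

\begin{proof}
We use only the equivariance of $\K$ and Proposition~\ref{prop:average}. After pulling back $\K$, we may therefore replace $M$ by the simply connected cover of its derived group.

\emph{First step: we may assume that $\theta$ has order prime to $p$.} Choose one simple factor of $M$ in each $\theta$-orbit. Let $M_0$ be their product and $M'$ the product of the other factors, so that $U=U_0\times U'$. Let $\theta_0$ be the automorphism of $M_0$ equal to $\theta^r$ on a factor whose orbit has length $r$.

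For $h$ in such a factor, $\theta$-conjugation by $h\,\theta(h)\cdots\theta^{r-1}(h)$ preserves $M_0$ and acts on it as $\theta_0$-conjugation by $h$. Thus $\K|_{M_0}$ is equivariant under $\theta_0$-conjugation. The map
$$U'\times U_0\to U,\qquad(g,v)\mapsto gv\,\theta(g)^{-1},$$
is an isomorphism, as one sees by solving for the components of $g$ one after another along each orbit. So $H_c^*(U_0,\K)$ is even, and we may replace $(M,\theta)$ by $(M_0,\theta_0)$.

Now $\theta$ acts on each connected Dynkin diagram with order at most $3$. In the linear case this order is $1$, since the action comes from a permutation of coordinates that preserves a total order. In both cases some power of $\theta$, with exponent prime to $p$, is conjugation by an element of the maximal torus. As $k=\overline\F_p$, the order of $\theta$ is finite and prime to $p$.

\emph{Second step: passage to the fixed group.} The group $H=M^\theta$ is connected and reductive, and $U_H=U^\theta$ is the unipotent radical of a Borel subgroup $B_H$ \cite[8.2]{St}. We claim that
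$$U\times^{U_H}U_H\to U,\qquad (g,v)\mapsto gv\,\theta(g)^{-1},$$
is bijective, where $U_H$ acts on itself by conjugation. Take the Jordan decomposition of an element of the coset $U\theta$ in $U\rtimes\langle\theta\rangle$. By the Schur--Zassenhaus theorem, its semisimple part is $g\theta g^{-1}$ for some $g\in U$, unique modulo $U_H$. Its unipotent part then lies in $gU_Hg^{-1}$. This proves the claim.

A bijective morphism between smooth connected varieties is a universal homeomorphism. Moreover $U/U_H$ is an affine space and $U\to U/U_H$ has a section. So the source is a product $\A^N\times U_H$, and by equivariance $\K$ pulls back to the inverse image of $\K|_{U_H}$. Hence $H_c^*(U_H,\K)$ is even.

\emph{Third step: the Springer map.} Let $\pi:\widetilde{\mathcal U}=H\times^{B_H}U_H\to H$ be given by $(h,v)\mapsto hvh^{-1}$. Over each Bruhat cell of $H/B_H$, the pair $(\widetilde{\mathcal U},\pi^*\K)$ is the product of that cell with $(U_H,\K)$. Therefore
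$$H_c^*(\widetilde{\mathcal U},\pi^*\K)=H_c^*(H,\K\otimes R\pi_*\Ql)$$
is even.

Let $n=\dim H/B_H$, and let $\delta_1$ be the skyscraper sheaf at $1$. The cycle class of $\pi^{-1}(1)=H/B_H$, and integration over this fibre, give maps
$$\delta_1[-2n](-n)\to R\pi_*\Ql\to\delta_1[-2n](-n).$$
Their composite is the self-intersection number of $H/B_H$ in $\widetilde{\mathcal U}$. This is the degree of the top Chern class of $H\times^{B_H}\mathrm{Lie}\,U_H$. Up to sign it is the order of the Weyl group of $H$, so it is not zero. Thus $\K_1[-2n](-n)$ is a direct summand of an even module.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:coh}}\label{subsec:euler}

By Proposition~\ref{prop:even}, the total dimension equals the Euler characteristic. Recall that the compactly supported Euler characteristic $\chi_c$ of a torus-equivariant complex can be computed on the fixed locus.

The cocharacter $\xi=\sum_{\alpha\in R_x^+}\alpha^\vee$ is fixed by $\theta$, so it acts on $\X_{\leq\mu}(A)$ compatibly with $\I_\mu$. It is regular in $M$, so its fixed points on the flag varieties $ML_\lambda$ are the points $L_\lambda$. Push $\I_\mu$ forward, with compact supports, along the retractions of (b). We find that $\chi(\X_{\leq\mu}(A),\I_\mu)$ is the sum over $\lambda\in Y$ of the numbers $\chi_c(\X_{\leq\mu}(A)\cap P^+L_\lambda,\I_\mu)$.

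By Lemma~\ref{lem:contr} with $m=1$, and by \eqref{eq:straight}, the term for $\lambda$ equals $\chi_c(P^+L_\lambda\times\{L_{\Phi\lambda}\},\I_\mu)$. Now the whole torus $T$ acts, and its only fixed point is $(L_\lambda,L_{\Phi\lambda})$. By Lusztig's theorem \cite{Lus}, the Euler characteristic of the stalk there is the weight multiplicity $\dim V_\mu(\Phi\lambda-\lambda)$. Hence
$$\chi(\X_{\leq\mu}(A),\I_\mu)=\sum_{\lambda\in Y}\dim V_\mu\big(\tau+(bw-1)\lambda\big)
=\dim\Hom_{\hat T_w}(\chi_A,V_\mu),$$
since $bw-1$ is injective. This proves Theorem~\ref{th:coh}. \qed

\medskip

Put $\mathsf P_\mu(q)=\sum_i\dim H^{2i}(\X_{\leq\mu}(A),\I_\mu)\,q^i$. Let $\Pi_{\nu\mu}(q)$ be the Kazhdan--Lusztig polynomial giving the trace of Frobenius on the stalks of $\I_\mu$ along $\Gr_\nu$.

\begin{cor}\label{cor:count}
Keep the hypotheses of Theorem~\ref{th:coh}. Define polynomials $\mathsf N_\nu$ by the unitriangular system $\mathsf P_\mu=\sum_{\nu\leq\mu}\Pi_{\nu\mu}\mathsf N_\nu$. Then $\X_\mu(A)$ has $\mathsf N_\mu(q)$ points over every extension $\F_q$ of a large enough finite field, and $\dim\X_\mu(A)=\deg\mathsf N_\mu$. The Euler characteristic of $\X_{\leq\mu}(A)$ is the number of distinct weights of $V_\mu$ in $\tau+(bw-1)Y$.
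\end{cor}

\begin{proof}
The point count follows from the trace formula, and the dimension from the Lang--Weil estimate. For the last assertion, repeat the computation above with the constant sheaf in place of $\I_\mu$.
\end{proof}

\section{The linear case and deformation spaces}\label{sec:lin}

\subsection{CM types and their index}\label{subsec:cm}

In the linear case, $\Phi$ is a semilinear operator on $D=\bigoplus_{j\in\Z/f}D_j$ sending $D_j$ to $D_{j+1}$. Each $D_j$ has a $K$-basis $(e_i)_{i\in\Omega_j}$ with $d$ elements. Put $\Omega=\bigsqcup\Omega_j$. For $A=u^\tau n$, the map $w$ is a permutation of $\Omega$, and
$$\Phi e_i\in k^\times u^{\tau_{wi}}e_{wi},\qquad x_{wi}=bx_i+\tau_{wi}.$$
Say that $i,i'\in\Omega$ are \emph{congruent} if they lie in the same $\Omega_j$ and $x_i\equiv x_{i'}\pmod\Z$. The roots in $R_x$ are the pairs of distinct congruent indices.

The element $A$ is standard if and only if no cycle of $w$ contains two distinct congruent indices. Indeed, a power of $w$ that preserves a congruence class, and a total order on it, fixes that class pointwise. Conversely, under this condition, any ordering of the cycles defines a $w$-stable positive system.

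Assume that $A$ is standard. Each cycle $c$ spans a summand $D_c$ of $(D,\Phi)$. We make the following normalisations.
\begin{itemize}
\item Isomorphic summands are identified, and they are given the same basis.
\item Each cycle has a marked index $i_c\in c$, chosen compatibly with these identifications.
\item The cycles are totally ordered, so that each isomorphism class is an interval.
\end{itemize}
Write $c(i)$ for the cycle of $i$. We choose $R_x^+$ so that a root group $e_i\mapsto e_i+zu^me_{i'}$ of depth zero lies in $U$ exactly when $c(i')>c(i)$. Order the vectors $u^ne_i$ of $D_j$ lexicographically by $(n-x_i,c(i))$. The positive affine roots are then those that raise this order.

\begin{deftn}
Let $\Sigma\subset\Omega\times\{1,\dots,e\}$. Put $a_i=\#\{s\mid(i,s)\in\Sigma\}$ and
$$y_i=\sum_{n\geq1}\frac{a_{w^ni}}{b^n},\qquad
y_i(s)=y_i+\#\{t\leq s\mid(i,t)\in\Sigma\}.$$
We call $\Sigma$ a \emph{CM type} of $A$ if $x+y\in\Z^\Omega$. It has \emph{signature} $\br$ if it has $r_{j,s}$ elements in each $\Omega_j\times\{s\}$. It is \emph{sorted} if $y_{i_c}\geq y_{i_{c'}}$ whenever $c<c'$ and $D_c\simeq D_{c'}$. Its \emph{index} $\ind(\Sigma)$ is the number of triples $(i,i',s)$, with $i$ and $i'$ in the same $\Omega_j$, such that
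\begin{equation}\label{eq:index}
(i,s)\in\Sigma,\qquad(i',s)\notin\Sigma,\qquad
\big(y_{i'}(s),c(i')\big)>_{\mathrm{lex}}\big(y_i(s),c(i)\big).
\end{equation}
\end{deftn}

The vector $y$ is the unique solution of $a_{wi}=by_i-y_{wi}$. So $\Sigma$ is a CM type if and only if $a=\Phi\lambda-\lambda$ for some $\lambda\in\Z^\Omega$, and then $\lambda=x+y$.

Consider an isomorphism class of $m$ summands, and let $m_1,m_2,\dots$ be the multiplicities of the values taken by $y_{i_c}$ on it. Form the Gaussian multinomial coefficient $[m]_q!/\prod_t[m_t]_q!$. Let $\mathsf M_\Sigma(q)$ be the product of these coefficients over all classes. It equals $1$ if the $D_c$ are pairwise non-isomorphic. The formula announced in Theorem~\ref{th:pav} is
\begin{equation}\label{eq:poincare}
\sum_i\dim H^{2i}(\tX_\br(A),\Ql)\,q^i=\sum_\Sigma\mathsf M_\Sigma(q)\,q^{\ind(\Sigma)},
\end{equation}
where $\Sigma$ runs over the sorted CM types of $A$ of signature $\br$. Permuting isomorphic summands shows that its value at $q=1$ is the number of all CM types of signature $\br$.

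\subsection{An example in dimension $2$}

Take $d=2$, $f=1$, $b=3$, $e=4$, $A=1$ and all $r_{j,s}=1$. A CM type is a word of length $4$ in the letters $1$ and $2$, in which each letter occurs an even number of times. There are eight of them.

The word $1111$ has $y=(2,0)$, index $0$ and $\mathsf M_\Sigma=1+q$. The word $2222$ is not sorted. The six other words have $y=(1,1)$ and $\mathsf M_\Sigma=1$, with the following indices:
$$\begin{array}{c|cccccc}
\Sigma&1212&1122&1221&2112&2121&2211\\\hline
\ind(\Sigma)&0&1&1&1&2&2
\end{array}$$
The Poincar\'e polynomial is $(1+q)+(1+3q+2q^2)$. This can be seen directly: $\tX_\br(1)$ is the disjoint union of a projective line and the Springer fibre of type $(2,2)$.

\subsection{Proof of Theorem \ref{th:pav}}

Call $\lambda\in\Z^\Omega$ \emph{sorted} if $\lambda_{i_c}\geq\lambda_{i_{c'}}$ whenever $c<c'$ and $D_c\simeq D_{c'}$. For such a pair $x_{i_c}=x_{i_{c'}}$, so this agrees with the notion for CM types. It says that the root group $e_{i_c}\mapsto e_{i_c}+ze_{i_{c'}}$ fixes $L_\lambda$.

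\begin{lemme}\label{lem:sorted}
If $\lambda$ is sorted, then $\Psi(1,\cdot)$ is an automorphism of $C_\lambda$.
\end{lemme}

\begin{proof}
We check the hypothesis of Proposition~\ref{prop:straight}(ii). The map $\psi$ is equivariant for the cocharacter $\xi$ of \S\ref{subsec:euler}, which has positive weights on source and target. It is therefore enough to show that its differential at the origin is invertible. This differential is $1-\mathrm{pr}\circ\theta$ on $\mathrm{Lie}\,J_\lambda^0$, where $\mathrm{pr}$ is the projection along the other root spaces.

Decompose according to the $\theta$-orbits of roots. If an orbit is not contained in the set of roots of $J_\lambda^0$, then $\mathrm{pr}\circ\theta$ is nilpotent on the corresponding block. So a non-zero kernel would give an orbit contained in that set and carrying a non-zero $\theta$-fixed vector.

Such an orbit consists of pairs $(w^ni,w^ni')$ with $i\in c$, $i'\in c'$ and $c<c'$. No cycle contains two distinct congruent indices, so the orbit is the graph of a bijection $c\to c'$. The fixed vector is then an isomorphism $D_c\to D_{c'}$ commuting with $\Phi$. By our normalisation, $i_c$ and $i_{c'}$ are congruent, so the orbit contains $(i_c,i_{c'})$. But this is not a root of $J_\lambda^0$, because $\lambda$ is sorted.
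\end{proof}

\begin{lemme}\label{lem:cells}
Let $\lambda$ be sorted. The part of $\tX_\br(A)$ over $C_\lambda$ is paved by affine spaces. There is one cell, of dimension $\ind(\Sigma)$, for each CM type $\Sigma$ of signature $\br$ with $x+y=\lambda$.
\end{lemme}

\begin{proof}
Let $Z$ be the variety of all chains of type $\br$ with $L^e=L_{\Phi\lambda}$. It is an iterated Grassmannian bundle, so it is smooth and projective. Given a chain in $\tX_\br(A)$ with $L^0=gL_\lambda\in C_\lambda$, translate it by $\Phi(g)^{-1}$. By Lemma~\ref{lem:sorted}, this identifies the part of $\tX_\br(A)$ over $C_\lambda$ with $\{L^\bullet\in Z\mid L^0\in C_\lambda\}$.

By (c), the latter set is the union of the attracting cells, for $\gamma_{x'}$, of the fixed chains with $L^0=L_\lambda$. These chains are
$$L^s=\bigoplus_i u^{\lambda_i(s)}\O e_i,\qquad \lambda_i(s)=x_i+y_i(s),$$
for $\Sigma$ as in the statement. At such a point, the tangent space of $Z$ is filtered with quotients $\Hom(L_j^{s-1}/L_j^s,\ u^{-1}L_j^s/L_j^{s-1})$. These have a basis of weight vectors
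$$u^{\lambda_i(s)-1}e_i\mapsto u^{\lambda_{i'}(s)-1}e_{i'},\qquad(i,s)\in\Sigma,\quad(i',s)\notin\Sigma.$$
The weight is positive when this map raises the order of \S\ref{subsec:cm}. That is condition \eqref{eq:index}.
\end{proof}

It remains to assemble these pieces. Let $H$ be the product, over the isomorphism classes of summands, of the groups $\GL_m(k)$ mixing the $m$ copies. It commutes with $\Phi$, so it acts on $\tX_\br(A)$.

Let $M_1\subset M$ be the Levi subgroup preserving the sum of the $D_c$ in each class. For each class, it has one factor $\GL_m$ for each position in the cycle, and $H$ is embedded diagonally. Since the classes are intervals, $Q=M_1I$ is a parahoric subgroup with Levi factor $M_1$.

Every $Q$-orbit in $\Gr$ contains a point $L_\lambda$ with $\lambda$ sorted. The orbit retracts onto $M_1L_\lambda$, which is a product of flag varieties. Keeping only the factors at the marked positions gives an $H$-equivariant morphism
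$$QL_\lambda\to H/H_\lambda,$$
where $H_\lambda$ is the parabolic subgroup determined by the $\lambda_{i_c}$. As $\lambda$ is sorted, $I$ fixes the base point of $H/H_\lambda$. The fibre over it is thus the union of the cells $C_{\lambda'}\subset QL_\lambda$ with $\lambda'_{i_c}=\lambda_{i_c}$ for all $c$. These $\lambda'$ are exactly the sorted ones in the orbit.

The corresponding fibre in $\tX_\br(A)$ is paved by Lemma~\ref{lem:cells}. Over a Bruhat cell of $H/H_\lambda$, the action of $H$ identifies the preimage in $\tX_\br(A)$ with the product of the cell and this fibre. We obtain a paving, ordered first by $Q$-orbits, then by Bruhat cells, then by the cells of the fibre. The Poincar\'e polynomial of $H/H_\lambda$ is $\mathsf M_\Sigma(q)$, which gives \eqref{eq:poincare}. \qed

\begin{rem}\label{rem:invert}
Let $V_\br=\bigotimes_{j,s}\bigwedge^{r_{j,s}}$, where the factor $(j,s)$ is a representation of the $j$-th copy of $\GL_d$. Let $\mu_\br$ be its highest weight. By geometric Satake \cite{MV,Zhu} and proper base change, the polynomial \eqref{eq:poincare} equals
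$$\sum_{\mu\leq\mu_\br}[V_\br:V_\mu]\;q^{\langle\rho_G,\mu_\br-\mu\rangle}\,\mathsf P_\mu(q).$$
After multiplying $A$ by a power of $u$, any given $\mu$ has non-negative entries, and is therefore of the form $\mu_\br$. This unitriangular system determines all the $\mathsf P_\mu$, and hence the polynomials $\mathsf N_\mu$ of Corollary~\ref{cor:count}.
\end{rem}

\subsection{Proof of Theorem \ref{th:def}}\label{subsec:def}

Take $b=p$. Let $e$ and $f$ be the ramification index and residue degree of $F$. Let $\varpi$ be a uniformiser, with Eisenstein polynomial $\mathcal E(u)$. Label the embeddings of $F$ as $\kappa_{j,s}$, where $j$ is the induced embedding of $k_F$. We use the contravariant correspondence between Galois representations and $\varphi$-modules. Let $A$ describe the $\varphi$-module of $\bar\rho$.

\paragraph{The two notions of CM type agree.}
The $\varphi$-module of $\Ind_{F_c}^F\bar\chi_c$ is obtained by restriction of scalars from the rank one module of $\bar\chi_c$ over $k_c\otimes_{\F_p}k((u))$. It has the form of \S\ref{subsec:cm}, with the single cycle $c=\Hom(k_c,k)$ and $wi=i\circ\mathrm{Frob}^{-1}$. Hence $\Omega\times\{1,\dots,e\}$ is the set of embeddings of the fields $F_c$ into $\Qp$.

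By the classical computation in rank one \cite{Ray}, a module with exponents $(a_i)_{i\in c}$ has inertial character $\prod\omega_i^{a_i}$. Two such characters agree if and only if the exponents are congruent modulo $(pw-1)\Z^c$. This identifies the CM types of $A$ with those of $\bar\rho$. It also shows that $A$ is standard. Indeed, two congruent indices in $c$ would give two conjugates of $\bar\chi_c$ that agree on inertia, and $\Ind\bar\chi_c$ would be reducible.

If $\bar\rho$ is not finite flat, then $R_\br=0$. There is also no CM type, since a CM type gives a Barsotti--Tate lift. So we assume from now on that $\bar\rho$ is finite flat.

\paragraph{A smooth model.}
Let $R$ be the framed flat deformation ring of $\bar\rho$ over $\Lambda$. We use the following results of Kisin \cite[\S2, in particular 2.1.11, 2.2.11, 2.4.6 and 2.4.8]{Kis}.
\begin{itemize}
\item There is a projective $R$-scheme $\mathcal{GR}$ classifying the Breuil--Kisin lattices $\mathfrak M$, with $\mathcal E\mathfrak M\subset\varphi^*\mathfrak M\subset\mathfrak M$, in the $\varphi$-module of the universal deformation.
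\item The map $\mathcal{GR}[1/p]\to\Spec R[1/p]$ is an isomorphism. The open and closed subscheme where $\mathfrak M/\varphi^*\mathfrak M$ has rank $r_\kappa$ at each $\kappa$ is $\Spec R_\br[1/p]$.
\item On the torsor of trivialisations of $\mathfrak M/\mathcal E\mathfrak M$, the submodule $\varphi^*\mathfrak M/\mathcal E\mathfrak M$ defines a morphism to the scheme of $\O_F$-stable subbundles of $(\O_F\otimes\Lambda)^d$. This morphism is formally smooth on completed local rings at closed points.
\end{itemize}

Let $\mathcal Y\to\mathcal{GR}$ be the projective scheme of filtrations
$$\mathfrak M/\mathcal E\mathfrak M=\mathcal F^0\supset\dots\supset\mathcal F^e=\varphi^*\mathfrak M/\mathcal E\mathfrak M$$
such that $\mathcal F_j^{s-1}/\mathcal F_j^s$ is locally free of rank $r_{j,s}$ and killed by $u-\kappa_{j,s}(\varpi)$. The scheme of such filtrations of $(\O_F\otimes\Lambda)^d$, with the last term left free, is the splitting model of \cite{PR05}. It is an iterated Grassmannian bundle over $\Lambda$. So the completed local rings of $\mathcal Y$ at closed points are formally smooth over $\Lambda$.

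After inverting $p$, the filtration is determined by the eigenspaces of $u$. Hence $\mathcal Y[1/p]=\Spec R_\br[1/p]$. The reduced geometric fibre of $\mathcal Y$ over the closed point of $\Spec R$ is $\tX_\br(A)$.

\paragraph{Comparison of cohomology.}
Let $\Lambda'$ be the ring of integers of a finite extension of $\Lambda[1/p]$. The scheme $\mathcal Y_{\Lambda'}$ is regular, and a uniformiser of $\Lambda'$ cuts out a regular divisor in it. Let $\jmath$ be the inclusion of the complement.

By absolute purity \cite{Fuj}, $\jmath_*(\Z/\ell^n)=\Z/\ell^n$, the sheaf $R^1\jmath_*(\Z/\ell^n)$ is generated by the Kummer class of the uniformiser (up to a Tate twist), and the higher direct images vanish. The Kummer class dies after a ramified extension of degree $\ell^n$. In the limit over $\Lambda'$ we get $R\jmath_*(\Z/\ell^n)=\Z/\ell^n$.

The ring $R\otimes_\Lambda\overline\Z_p$ is strictly henselian, being a filtered colimit of complete local rings, with residue field $k$. Proper base change now gives
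$$H^*(\mathcal D_\br(\bar\rho),\Z/\ell^n)=H^*(\mathcal Y_{\overline\Z_p},\Z/\ell^n)=H^*(\tX_\br(A),\Z/\ell^n).$$
Theorem~\ref{th:def} follows from Theorem~\ref{th:pav}. \qed

\section{Irreducible components of the varieties $\X_\mu(1)$}\label{sec:comp}

We now take $\sigma_0=1$ and $A=1$. Then $x=0$, $M=G$ and $\theta$ is the identity. Let $N$ be the unipotent radical of $B$. We use three results on the affine Grassmannian. The first two are in \cite{MV,Zhu}. The third is the geometric Casselman--Shalika formula \cite[Theorem 1]{FGV}, read in top degree.

\begin{itemize}
\item[(1)] The variety $\mathcal S(\eta,\nu)=\{L\in N(K)L_\eta\mid\inv(L,L_\nu)=\mu\}$ is empty or of pure dimension $\langle\rho_G,\eta+\mu-\nu\rangle$.

\item[(2)] For $\eta$ and $\nu$ dominant, $\{L\in\Gr_\eta\mid\inv(L,L_\nu)=\mu\}$ has exactly $[V_\eta\otimes V_\mu:V_\nu]$ irreducible components of dimension $\langle\rho_G,\eta+\mu-\nu\rangle$.

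\item[(3)] Let $\mathrm{res}:N(K)\to k$ be the sum of the residues of the simple root coordinates. For $\eta$ and $\nu$ dominant, it induces a function on $\mathcal S(\eta,\nu)$. Exactly $[V_\eta\otimes V_\mu:V_\nu]$ irreducible components of $\mathcal S(\eta,\nu)$ have the property that the associated Artin--Schreier sheaf is generically trivial on them.
\end{itemize}

\subsection{One stratum}

For $\lambda\in Y$ put
$$\Delta(\lambda)=\langle\rho_G,\mu-(b-1)\lambda\rangle,\qquad
c(\lambda)=\sum_{v\in W}\sgn(v)\dim V_\mu(b\lambda-v\lambda).$$

\begin{lemme}\label{lem:stratum}
Let $\lambda$ be dominant. The variety $\X_\mu(1)\cap\Gr_\lambda$ has dimension at most $\Delta(\lambda)+\dim G/B$. It has exactly $c(\lambda)$ irreducible components of that dimension.
\end{lemme}

\begin{proof}
The group $G$ acts on $\X_\mu(1)$. So $\X_\mu(1)\cap\Gr_\lambda$ is a homogeneous bundle over the flag variety $GL_\lambda$. We have $P^+L_\lambda=N(u\O)L_\lambda$. By Lemma~\ref{lem:contr}, the fibre is isomorphic to
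$$\mathcal F=N(u\O)L_\lambda\cap\mathcal S(\lambda,b\lambda).$$
By (1), $\dim\mathcal F\leq\Delta(\lambda)$, which gives the bound. If $\lambda$ is singular, then $\dim GL_\lambda<\dim G/B$ and $c(\lambda)=0$, so we are done. If $\mu-(b-1)\lambda$ is not in the coroot lattice, then $\mathcal F$ is empty and again $c(\lambda)=0$.

In the remaining case we count the components of $\mathcal F$ of dimension $\Delta(\lambda)$; the stabiliser of $L_\lambda$ is connected and preserves each of them. Up to universal homeomorphism, $\mathcal F$ depends only on the adjoint group. So we may assume that some $\delta\in Y$ pairs to $1$ with every simple root. The coweights $\eta=\lambda-\delta$ and $\nu=b\lambda-\delta$ are dominant, and Weyl's character formula gives $[V_\eta\otimes V_\mu:V_\nu]=c(\lambda)$.

Translation by $u^{-\delta}$ identifies $\mathcal F$ with $N'L_\eta\cap\mathcal S(\eta,\nu)$, where $N'=u^{-\delta}N(u\O)u^\delta$. We must count the components of $\mathcal S(\eta,\nu)$ whose generic point lies in $N'L_\eta$. Observe that
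$$N(\O)\subset N'\subset\ker(\mathrm{res}).$$
By the second inclusion and (3), there are at most $c(\lambda)$ of them.

For the lower bound we argue as in \cite{And}. The orbit $\Gr_\eta$ meets $N(K)L_{\eta'}$ only for $\eta'\leq\eta$, and $\Gr_\eta\cap N(K)L_\eta=N(\O)L_\eta$. By (1), the sets $\mathcal S(\eta',\nu)$ with $\eta'<\eta$ have dimension less than $\Delta(\lambda)$. So each of the $c(\lambda)$ components in (2) has its generic point in $N(\O)L_\eta\subset N'L_\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{th:St}}

The inequality follows from Lemma~\ref{lem:stratum}. Let $Z'$ be a component of $\X_\mu(1)\cap\Gr_\lambda$ of dimension $\Delta(\lambda)+\dim G/B$, and let $Z$ be a component of $\X_\mu(1)$ containing it. Then $\lambda_Z\geq\lambda$, so
$$\dim Z\leq\Delta(\lambda_Z)+\dim G/B\leq\dim Z'.$$
Hence $Z$ is the closure of $Z'$. The number we seek is therefore $\sum c(\lambda)$, summed over dominant $\lambda$.

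The function $c$ is $W$-invariant and vanishes on singular coweights. Since $(b-v)Y=(bv^{-1}-1)Y$, the sum equals
$$\frac1{|W|}\sum_{\lambda\in Y}c(\lambda)
=\frac1{|W|}\sum_{v\in W}\sgn(v)\dim V_\mu^{\hat T_v}.$$
The $\hat T_v$ are the groups of rational points of the maximal tori of the split group $\hat G$ over $\F_b$. By \cite[\S7]{DL}, the Steinberg character is
$$\St=\frac1{|W|}\sum_{v\in W}\sgn(v)\Ind_{\hat T_v}^{\hat G(\F_b)}1.$$
So our sum is the scalar product of $\St$ with the Brauer character of the Weyl module. The Steinberg module is simple and projective, so this is $[V_\mu:\St]$. \qed

\begin{cor}\label{cor:odd}
Let $G=\GL_3$, $b=p$ and $\mu=(n,0,-n)$. For large $n$, the variety $\X_{\leq\mu}(1)$ has non-zero odd cohomology with coefficients in $\Ql$. In particular it has no paving by affine spaces.
\end{cor}

\begin{proof}
We have $\dim V_\mu=(n+1)^3$, and the centre acts trivially. By Weyl's formula, the character of $V_\mu$ at a fixed non-central semisimple element is $O(n)$. So $[V_\mu:\St]$ grows like a positive multiple of $n^3$. As $\X_\mu(1)$ is open in $\X_{\leq\mu}(1)$, the latter has at least that many irreducible components. Their classes in homology are linearly independent and of even degree. But the Euler characteristic is $O(n^2)$ by Corollary~\ref{cor:count}.
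\end{proof}

\section{Perspectives and questions}\label{sec:persp}

\subsection{What happens without semisimplicity?}

Our theorems say nothing about non-semisimple $\varphi$-modules, and the cohomology does not depend only on the semisimplification. For example, take $G=\GL_2$, $\mu=(b-1,0)$ and $A\in G(k)$. Then $\X_{\leq\mu}(A)$ is the variety of $A$-stable lines in $k^2$. It is a projective line for $A=1$, and a point for a non-trivial unipotent $A$. For the tame elements $mA$ with $m\in M$, the cohomology is a stalk of the complex $\K$, and Springer theory is the natural tool to compute it.

\subsection{Other weights and other groups}

For Hodge--Tate weights slightly beyond the Barsotti--Tate range, Bartlett \cite{Bar} constructs formally smooth resolutions of crystalline deformation rings by strongly divisible lattices. We expect Theorem~\ref{th:def} to extend to that setting, but we have not proved it.

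For fixed $\lambda$, the index \eqref{eq:index} is an inversion number of the kind that defines LLT polynomials. Grojnowski and Haiman \cite{GH} have defined such polynomials for every root system. It would be interesting to express the polynomials $\mathsf P_\mu$ of a general group in these terms, for all semisimple $A$.

\begin{thebibliography}{99}

\bibitem{And} J. Anderson, \emph{A polytope calculus for semisimple groups}, Duke Math. J. 116 (2003).

\bibitem{Bar} R. Bartlett, \emph{Potential diagonalisability of pseudo-Barsotti--Tate representations}, arXiv:2001.08660.

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973); \emph{Some properties of the decompositions of algebraic varieties determined by actions of a torus}, Bull. Acad. Polon. Sci. 24 (1976).

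\bibitem{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem{Car} X. Caruso, \emph{Estimation des dimensions de certaines vari\'et\'es de Kisin}, arXiv:1005.2394.

\bibitem{CN} M. Chen, S. Nie, \emph{Connectedness of Kisin varieties associated to absolutely irreducible Galois representations}, arXiv:2007.06861.

\bibitem{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem{Fuj} K. Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv. Stud. Pure Math. 36 (2002).

\bibitem{GH} I. Grojnowski, M. Haiman, \emph{Affine Hecke algebras and positivity of LLT and Macdonald polynomials}, preprint (2007).

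\bibitem{Hel} E. Hellmann, \emph{On the structure of some moduli spaces of finite flat group schemes}, arXiv:0810.5277; \emph{Connectedness of Kisin varieties for $\GL_2$}, arXiv:1008.3071.

\bibitem{Im1} N. Imai, \emph{Finite flat models of constant group schemes of rank two}, Proc. Amer. Math. Soc. 138 (2010), 3827--3833.

\bibitem{Im2} N. Imai, \emph{Ramification and moduli spaces of finite flat models}, Ann. Inst. Fourier 61 (2011), 1943--1975.

\bibitem{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009), 1085--1180.

\bibitem{Lus} G. Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem{Nie} S. Nie, \emph{Irreducible components of affine Deligne--Lusztig varieties}, Camb. J. Math. 10 (2022).

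\bibitem{PR05} G. Pappas, M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem{PR09} G. Pappas, M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\bibitem{Pat} L. Patimo, \emph{Charges via the affine Grassmannian}, arXiv:2106.02564.

\bibitem{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974), 241--280.

\bibitem{Sav} C. Savel, \emph{Sur la dimension de certaines vari\'et\'es de Kisin : le cas de la restriction des scalaires de $\GL_d$}, thesis, Universit\'e de Rennes 1 (2015).

\bibitem{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem{ZZ} R. Zhou, Y. Zhu, \emph{Twisted orbital integrals and irreducible components of affine Deligne--Lusztig varieties}, Camb. J. Math. 8 (2020).

\bibitem{Zhu} X. Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. 24 (2017).

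\end{thebibliography}

\end{document}
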